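\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Rb}{\overline{\mathbb R}{}^n}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title{Weierstrass theorem, omitted values and quasiregular maps with prescribed fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Weierstrass theorem for quasiregular maps in every dimension $n\geq 3$. On any domain, zeros and poles can be placed on arbitrary discrete sets, with arbitrary local indices and with dilatation depending only on $n$. More generally, if finitely many values can be omitted by an entire quasiregular map, then their fibers can be prescribed at will. The proof rests on a surgery that removes a pole inside a thin tube and multiplies the dilatation by at most a dimensional constant.
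\end{abstract}

\section{Introduction}

Weierstrass showed that the zeros and poles of a meromorphic function can be prescribed, together with their multiplicities. The only requirement is that they form a \emph{discrete} set, by which we always mean a set with no accumulation point in the domain. A third fiber cannot be prescribed. For instance, by Picard's theorem a nonconstant meromorphic function in the plane cannot have three empty fibers.

In dimensions $n\geq3$ the role of meromorphic functions is played by quasiregular maps. A continuous map $f\in W^{1,n}_{loc}(\Omega,\R^n)$ on a domain $\Omega\subset\R^n$ is \emph{$K$-quasiregular} if
\begin{equation}\label{qr}
|Df|^n\leq KJ_f\quad\text{a.e.}
\end{equation}
We use the same name for maps into $\Rb=\R^n\cup\{\infty\}$ that satisfy this condition in M\"obius charts. A nonconstant quasiregular map has discrete fibers, and its local index $i(x,f)$ takes the place of the multiplicity.

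Omitted values of these maps have been studied extensively. Zorich \cite{Z} constructed a quasiregular map of $\R^n$ omitting $0$ and $\infty$. Rickman \cite{R80} proved that the number of values omitted by a nonconstant $K$-quasiregular map of $\R^n$ is bounded in terms of $n$ and $K$. In the opposite direction one has the following theorem, due to Rickman \cite{R85} for $n=3$ and to Drasin and Pankka \cite[Theorem 1.1]{DP} for $n\geq4$:
\begin{equation}\label{picard}
\text{every finite $P\subset\R^n$ is the omitted set of a quasiregular map $\R^n\to\R^n$.}
\end{equation}

Much less is known about nonempty fibers, since sums and products of quasiregular maps are not available. Pankka and Wu \cite{PW} prescribed finitely many finite fibers for maps of the sphere of finite degree. The first map with an essential singularity at $\infty$ that takes some value a finite, nonzero number of times was found by Warren \cite{W}. It is an analogue of $ze^z$ in $\R^3$ with exactly one zero. To our knowledge, it has remained open whether the Weierstrass theorem holds in any dimension $n\geq 3$. We show that it holds in all of them.

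\begin{theorem}\label{weier}
For each $n\geq3$ there is $K=K(n)$ with the following property. Let $\Omega\subset\R^n$ be a domain, let $A_0,A_\infty\subset\Omega$ be disjoint discrete sets, and let $m:A_0\cup A_\infty\to\{1,2,\dots\}$ be any function. Then there is a nonconstant $K$-quasiregular map $f:\Omega\to\Rb$ with
\[
f^{-1}(0)=A_0,\qquad f^{-1}(\infty)=A_\infty,\qquad i(a,f)=m(a)\quad(a\in A_0\cup A_\infty).
\]
\end{theorem}

This is a special case of a more general statement. Call a finite set $F\subset\Rb$ \emph{omissible} if some nonconstant quasiregular map $\R^n\to\Rb$ omits $F$. By Zorich's example $\{0,\infty\}$ is omissible, so Theorem \ref{weier} follows from the next theorem.

\begin{theorem}\label{main}
Let $n\geq3$ and let $F\subset\Rb$ be an omissible finite set. There is $K=K(n,F)$ with the following property. Let $\Omega\subset\R^n$ be a domain, let $A\subset\Omega$ be discrete, and let $b:A\to\Rb$ and $m:A\to\{1,2,\dots\}$ be any functions. Then there is a nonconstant $K$-quasiregular map $f:\Omega\to\Rb$ such that
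\[
f(a)=b(a),\quad i(a,f)=m(a)\quad(a\in A),\qquad f(\Omega\setminus A)\cap F=\emptyset .
\]
\end{theorem}

The hypothesis on $F$ is necessary, as one sees by taking $\Omega=\R^n$ and $A=\emptyset$. Together with (\ref{picard}), the theorem shows that in space there is no relation at all among finitely many fibers.

\begin{corollary}\label{fibers}
Let $n\geq3$ and let $b_1,\dots,b_q\in\Rb$ be distinct. There is $K=K(n,b_1,\dots,b_q)$ such that, for all pairwise disjoint discrete subsets $A_1,\dots,A_q$ of a domain $\Omega\subset\R^n$, some nonconstant $K$-quasiregular map $f:\Omega\to\Rb$ satisfies $f^{-1}(b_j)=A_j$ for every $j$. The local indices at the points of the $A_j$ can be prescribed as well.
\end{corollary}

\begin{remark}
For $q\geq3$ the corollary is false in the plane. By \cite{R80}, $K$ must tend to infinity with $q$. For $q\leq3$ it depends only on $n$, by M\"obius invariance.

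In Theorem \ref{main} one may add to $A$ an infinite discrete set on which $b$ is a constant outside $F$. Thus $f$ can always be taken of infinite degree, which gives Warren's existence theorem in all dimensions. If $A_0$ accumulates at every point of $\partial\Omega$, then the map in Theorem \ref{weier} has no quasiregular extension to a larger domain.
\end{remark}

\begin{remark}
Theorems \ref{weier} and \ref{main} do not depend on (\ref{picard}). It enters only in Corollary \ref{fibers} for $q\geq3$, and we quote it without reproving it. In \cite{DP} it is deduced from a stronger assertion about maps of bounded length distortion. We have doubts about that stronger assertion, and we use nothing about the omitting map except its existence. For $n\geq4$, what is proved here is that Corollary \ref{fibers} is equivalent to the published statement (\ref{picard}).
\end{remark}

Several earlier ideas enter the proof. Pushing poles to the boundary goes back to Runge. Nicks and Sixsmith \cite{NS} built an analogue of $z+e^z$ in $\R^3$ that is the identity on a half-space, and Warren obtained his example by combining it with a Zorich map. Lemma \ref{N} gives an explicit map of this kind in every dimension. In Lemma \ref{ext} we use the Zorich map much as a dominating spray is used in Gromov's Oka theory \cite{Gr}. We also use power maps as in Mayer \cite{M}, and Alexander's construction of branched covers \cite{Al}.

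The paper is organized as follows. Section 2 collects facts on quasiregular maps and two local modifications. Section 3 contains the main step, the removal of poles. In Section 4 we turn a map omitting $F$ into a map that meets $F$ exactly once. Theorem \ref{main} is proved in Section 5.

\section{Quasiregular maps}

Throughout, $n\geq3$. The letter $C$ and the sign $\simeq$ involve constants depending only on $n$. For a matrix $B$, we write $|B|$ and $\ell(B)$ for its largest and smallest singular values. Let $H=\R^{n-1}\times[0,\infty)$. We identify $\partial H$ with $\R^{n-1}$ and let $\pi$ be the orthogonal projection onto it. Quasiconformal maps and M\"obius maps are taken to be sense-preserving.

We use the following standard facts; see \cite{Rbook}. A nonconstant quasiregular map $f$ is discrete and open. Its branch set $B_f=\{x:i(x,f)>1\}$ is closed and has topological dimension at most $n-2$, and $f$ is a local homeomorphism off $B_f$. A closed set of dimension at most $n-2$ is nowhere dense and separates no domain. Local indices multiply under composition, and so do the constants $K$ in (\ref{qr}). A nonconstant quasiregular map defined on all of $\R^n$ has dense image.

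\begin{example}[Zorich map]
Fix a bi-Lipschitz map $\Phi$ of $[-1,1]^{n-1}$ onto the upper unit hemisphere, with $\Phi(x)=(x,\sqrt{1-|x|^2})$ near $0$. Extend it to $\R^{n-1}$ so that reflections in the faces of the cubes correspond to reflection in the equator. Put $Z(x,t)=e^t\Phi(x)$. Then $Z:\R^n\to\R^n\setminus\{0\}$ is locally Lipschitz, and
\begin{equation}\label{Z}
J_Z>0,\qquad \ell(DZ)\simeq|DZ|\simeq|Z|\quad\text{a.e.}
\end{equation}
Moreover $Z$ is smooth near some closed ball $\overline B(0,\delta_0)$, with $Z(0)=e_n$ and $DZ(0)=I$.
\end{example}

\begin{example}[winding maps]
Let $(r,\theta)$ be polar coordinates in the $(x_{n-1},x_n)$-plane, so that $H=\{0\leq\theta\leq\pi\}$. For an integer $j\geq0$, let $w_j:H\to\R^n$ replace $\theta$ by $(2j+1)\theta$ and keep the other coordinates. This map fixes $\partial H$ pointwise, preserves $|x|$, and has singular values $1,\dots,1,2j+1$. It covers the open lower half-space $j$ times and the open upper half-space $j+1$ times.
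\end{example}

We also need the quasiconformal Schoenflies theorem.

\begin{theorem}[Gehring \cite{Ge}]\label{gehring}
Let $h$ be a quasiconformal embedding of an open ball into $\R^n$, and let $D$ be a smaller concentric closed ball. Then $h|_D$ extends to a quasiconformal homeomorphism of $\Rb$.
\end{theorem}

\begin{lemma}\label{normal}
Let $f:\R^n\to\Rb$ be nonconstant and quasiregular, let $F\subset\Rb$ be finite, and let $D\subset\R^n\setminus F$ be a closed ball. There are quasiconformal homeomorphisms $\psi$ of $\R^n$ and $\vartheta$ of $\Rb$ such that $\vartheta$ fixes $F$ pointwise and $\vartheta\circ f\circ\psi$ is the identity on $D$.
\end{lemma}

\begin{proof}
Choose an open ball $U$ on which $f$ is injective and omits $F$. Let $D'\subset\R^n\setminus F$ be a closed ball, concentric with $D$ and slightly larger. By shrinking $D'$ and moving it along a path in $\Rb\setminus F$, we find a diffeomorphism $\vartheta$ of $\Rb$ that fixes $F$ pointwise and satisfies $\vartheta^{-1}(D')\subset f(U)$.

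By Theorem \ref{gehring}, the restriction of $(\vartheta\circ f|_U)^{-1}$ to $D$ extends to a quasiconformal homeomorphism $\psi$ of $\Rb$. Since $\psi^{-1}(\infty)\notin D$, we may precompose with a diffeomorphism supported off $D$ to get $\psi(\infty)=\infty$.
\end{proof}

The next lemma creates a point with a given value and index, at the price of some simple poles. Here \emph{simple} means of index one.

\begin{lemma}\label{plant}
Let $U\subset\R^n$ be an open ball with center $c$, let $z\in\R^n\setminus U$, and let $m\geq1$. There is a $K_0$-quasiregular map $\beta:\Rb\to\Rb$, with $K_0=K_0(n)$, such that:
\begin{itemize}
\item[(i)] $\beta$ is the identity outside a compact subset of $U$;
\item[(ii)] in $U$, the value $z$ is taken only at $c$, and $i(c,\beta)=m$;
\item[(iii)] $\beta$ has finitely many poles in $U$, and they are simple.
\end{itemize}
\end{lemma}

\begin{proof}
First let $m=1$, and write $U=B(c,3r)$. Extend $w_1$ by the identity to $\Rb$, and conjugate it by a M\"obius map taking $H\cup\{\infty\}$ onto $\overline B(c,r)$. The resulting map takes each value outside $U$ exactly once in $U$, with index one, at a point of $B(c,r)$. Let $c'$ be the point where it takes the value $z$. Precompose with the $2$-bi-Lipschitz homeomorphism
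\[
x\mapsto x+\max\Big\{0,1-\frac{|x-c|}{2r}\Big\}(c'-c).
\]
This gives $\beta$. It still takes each value outside $U$ exactly once in $U$, with index one.

Now let $m$ be arbitrary. Put $k=n-1$ and choose an odd integer $d$ with $d^k\leq m<(d+2)^k\leq3^kd^k$. Define $L:S^k\to S^k$ on the upper hemisphere by $L(\Phi(x))=\Phi(dx)$ for $x\in[-1,1]^k$, and extend it so that it commutes with reflection in the equator. It is continuous because $d$ is odd.

The sphere splits into $2d^k$ cells, each mapped by $L$ onto a hemisphere, and $d^k$ of them go to the upper one. On each of these $d^k$ cells, postcompose $L$ with a map $w_j$, where $0\leq j\leq3^k$ and the chosen integers $j$ add up to $m-d^k$. We get a Lipschitz map $L':S^k\to S^k$ of degree $m$. Almost everywhere it has positive Jacobian and singular values $\simeq d$. Hence
\[
\Pi(r\omega)=r^dL'(\omega),\qquad r\geq0,\ \omega\in S^k,
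\]
defines a $C$-quasiregular self-map of $\Rb$ with $\Pi^{-1}(0)=\{0\}$ and $i(0,\Pi)=m$. Its branch values lie in $\partial H\cup\{\infty\}$.

Let $\Pi'$ be $\Pi$ followed by a M\"obius map that sends $0,e_n,2e_n$ to $z,c,\infty$. Then $c$ and $\infty$ are not branch values of $\Pi'$. Let $\psi$ be a local inverse of $\Pi'$ on a small ball $U'\subset U$ about $c$. The set $\psi(U')$ contains neither $0$ nor a pole of $\Pi'$. The case $m=1$ gives a map $\beta_1$, equal to the identity outside a compact subset of $\psi(U')$, with $\beta_1(\psi(c))=0$. In $\psi(U')$ it takes the value $0$, and each of the values in $\Pi'^{-1}(\infty)$, exactly once and with index one. So we may take $\beta=\Pi'\circ\beta_1\circ\psi$ in $U'$, and the identity elsewhere.
\end{proof}

\section{Removal of poles}

We begin with a model map that is the identity on $\partial H$ and expands exponentially inside $H$.

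\begin{lemma}\label{N}
There is a locally Lipschitz map $N:H\to\R^n$, equal to the identity on $\partial H$, such that at almost every point $(x,t)\in H$,
\[
J_N>0,\qquad \ell(DN)\simeq|DN|\simeq e^t,\qquad |N-\pi|\leq Ce^t.
\]
\end{lemma}

\begin{proof}
We first define a planar map $(s,t)\mapsto(X,Y)$ for $t\geq1$. For $0\leq s\leq2$, write $\lambda=s/(3-t)$ in the first case below and $\rho=2e^{t-2}$ in the third, and put
\[
(X,Y)=\begin{cases}
\big((1+t)\lambda,\ t(1-\lambda)\big),&1\leq t\leq2,\ s\leq3-t,\\
\big(4-s,\ 2(3-t-s)\big),&1\leq t\leq2,\ s\geq3-t,\\
\big(s+\rho\min\{s,2-s\},\ \rho(1-s)\big),&t\geq2.
\end{cases}
\]
The formulas agree where the cases meet, and $X=s$ for $s=0,2$. Extend to all $s\in\R$ so that $X-s$ is odd, $Y$ is even, and both have period $4$.

In the three cases the Jacobian $j=X_sY_t-X_tY_s$ equals
\[
\frac{1+t-\lambda}{3-t},\qquad 2,\qquad \rho(\rho+1-s).
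\]
By inspection, $|X-s|$, $|Y|$ and the first derivatives of $X,Y$ are at most $Ce^t$. Also, almost everywhere,
\begin{equation}\label{planar}
j\simeq e^{2t},\qquad |X_s|\simeq e^t,\qquad \operatorname{sgn}X_s=\operatorname{sgn}Y,\qquad Y_s\neq0 .
\end{equation}

For $x\in\R^{n-1}$ and $t\geq1$, write $Y_i=Y(x_i,t)$ and set
\[
N_i=X(x_i,t)\quad(i<n),\qquad N_n=1+\operatorname{sgn}(Y_1\cdots Y_{n-1})\min_i|Y_i| .
\]
The last expression is a Lipschitz function of $(Y_1,\dots,Y_{n-1})$. Thus $N$ is locally Lipschitz, and $|DN|+|N-\pi|\leq Ce^t$.

At almost every point the numbers $|Y_i|$ are nonzero and distinct. If $|Y_k|$ is the least of them, then near this point $N_n=1+\varepsilon Y_k$, where $\varepsilon=\prod_{i\neq k}\operatorname{sgn}Y_i$. For $i\neq k$, the column $\partial N/\partial x_i$ has a single nonzero entry, which lies on the diagonal. Therefore (\ref{planar}) gives
\[
J_N=\varepsilon\, j(x_k,t)\prod_{i\neq k}X_s(x_i,t)=j(x_k,t)\prod_{i\neq k}|X_s(x_i,t)|\simeq e^{nt}.
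\]
Together with $|DN|\leq Ce^t$, this proves the estimates for $t\geq1$.

At $t=1$ we have $N_i=x_i$ for $i<n$, and $1\leq N_n\leq2$. For $0\leq t\leq1$ put $N(x,t)=(x,tN_n(x,1))$. In this layer $|DN|\leq C$ and $1\leq J_N\leq2$.
\end{proof}

Inserting $N$ at a small scale, we can extend a map from $\partial H$ to $H$ without creating zeros or poles. It is essential that $K_1$ below does not depend on $\Lambda$.

\begin{lemma}\label{ext}
Let $G:\R^{n-1}\to\R^n\setminus\{0\}$ be smooth. Let $B$ be a smooth field of $n\times n$ matrices on $\R^{n-1}$ with $DG=B|_{\R^{n-1}}$, $\det B>0$ and $|B|\leq6\ell(B)$. Suppose that for some $\Lambda$,
\begin{equation}\label{slow}
|B(x)|\leq\frac{\Lambda|G(x)|}{1+|x|},\qquad |DB(x)|\leq\frac{\Lambda|B(x)|}{1+|x|}.
\end{equation}
Then $G$ extends to a locally Lipschitz map $S:H\to\R^n\setminus\{0\}$ with $0<|DS|^n\leq K_1J_S$ a.e., where $K_1=K_1(n)$.
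\end{lemma}

\begin{proof}
We write $C_\Lambda$ for constants depending on $n$ and $\Lambda$.

\emph{Step 1: a frame.} Let $\omega=G/|G|$. By (\ref{slow}), $|D^k\omega|\leq C_\Lambda(1+|x|)^{-k}$ for $k=1,2$. For fixed $x$ put $\omega_s=\omega(sx)$, and solve
\[
\dot Q_s=W_sQ_s,\qquad W_s=\dot\omega_s\omega_s^T-\omega_s\dot\omega_s^T,\qquad 0\leq s\leq1,
\]
where $Q_0$ is a fixed rotation with $Q_0e_n=\omega(0)$. Since $W_s$ is skew and $W_s\omega_s=\dot\omega_s$, each $Q_s$ is a rotation with $Q_se_n=\omega_s$. Duhamel's formula gives
\[
|D_xQ_1|\leq\int_0^1|D_xW_s|\,ds\leq C\int_0^1\big(|D\omega|+s|x||D^2\omega|+s|x||D\omega|^2\big)\,ds\leq C_\Lambda,
\]
where the derivatives of $\omega$ are evaluated at $sx$. Hence the conformal matrix $R=|G|Q_1$ satisfies
\[
Re_n=G,\qquad |DR|\leq C_\Lambda|R|.
\]
Put $M=R^{-1}B$ and $\alpha=|M|$. Then $\det M>0$, $\alpha\leq6\ell(M)$, $\alpha\leq\Lambda$ and $|DM|\leq C_\Lambda\alpha$. We regard $R$ and $M$ as functions on $H$ independent of $t$. Differentiating $Re_n=G$ in a direction $h\in\R^n$ gives
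\begin{equation}\label{cancel}
(D_hR)e_n=RM\pi h.
\end{equation}

\emph{Step 2: the extension.} For small $\epsilon>0$ and $y=(x,t)\in H$, set
\[
N_\epsilon(y)=\epsilon N(y/\epsilon),\qquad P=N_\epsilon-\pi,\qquad v=MP,\qquad S=R\,Z(v).
\]
The map $S$ is locally Lipschitz and has no zeros. On $\partial H$ we have $v=0$, so $S=G$ there. Write $\mu=e^{t/\epsilon}$. By Lemma \ref{N}, the singular values of $DN_\epsilon$ are $\simeq\mu$, and
\begin{equation}\label{v}
|P|\leq C\epsilon\mu,\qquad |v|\leq C\epsilon\alpha\mu.
\end{equation}

We check that the chain rule applies to $Z(v)$ almost everywhere. This is clear where $|v|\leq\delta_0$. Where $|v|>\delta_0$, (\ref{v}) gives $1\leq C_\Lambda\epsilon\mu$. Thus
\[
Dv=M\,DN_\epsilon-M\pi+(DM)P
\]
differs from $M\,DN_\epsilon$ by at most $C_\Lambda\epsilon\alpha\mu$, and is invertible if $\epsilon$ is small. By the area formula, preimages of null sets under $v$ are then null in this region.

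Consequently $DS=T_0+T_1+T_2$ a.e., where
\begin{align*}
T_0h&=R\,DZ(v)\,M\,DN_\epsilon h,\\
T_1h&=R\,DZ(v)\,(D_hM)P,\\
T_2h&=(D_hR)Z(v)-R\,DZ(v)\,M\pi h.
\end{align*}
Let $\Theta=|R||Z(v)|\alpha\mu$. By (\ref{Z}), $T_0$ has positive determinant and all its singular values are $\simeq\Theta$, with constants depending only on $n$. By (\ref{v}), $|T_1|\leq C_\Lambda\epsilon\Theta$. We claim that
\begin{equation}\label{T2}
|T_2|\leq C_\Lambda|R||Z(v)||v|.
\end{equation}
If $|v|>\delta_0$, this holds because each term of $T_2$ has norm at most $C_\Lambda|R||Z(v)|$. If $|v|\leq\delta_0$, we use (\ref{cancel}) to write
\[
T_2h=(D_hR)\big(Z(v)-e_n\big)-R\big(DZ(v)-I\big)M\pi h.
\]
Here $|Z(v)-e_n|+|DZ(v)-I|\leq C|v|$ and $|Z(v)|\simeq1$, so (\ref{T2}) holds again.

By (\ref{v}) and (\ref{T2}), $|T_1|+|T_2|\leq C_\Lambda\epsilon\Theta$. We fix $\epsilon$ so small that this is at most $\ell(T_0)/2$. Then $DS$ has positive determinant and singular values $\simeq\Theta$, which proves the lemma.
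\end{proof}

A \emph{ray} in $\Omega$ is a continuous map of a half-open interval into $\Omega$ that eventually leaves every compact subset of $\Omega$. Closedness and local finiteness are understood relative to $\Omega$.

\begin{proposition}\label{remove}
Let $g:\Omega\to\Rb$ be nonconstant and $K$-quasiregular, and let $z\in\R^n$. Let $p_i$ be distinct simple poles of $g$. Let $\{U_i\}$ be a locally finite family of open subsets of $\Omega$ such that $U_i$ contains a ray starting at $p_i$.

Then there are pairwise disjoint closed sets $C_i\subset U_i$ with $p_i\in\inte C_i$, and a nonconstant $K_2K$-quasiregular map $\tilde g:\Omega\to\Rb$, where $K_2=K_2(n)$, such that $\tilde g=g$ outside $\bigcup C_i$ and $\tilde g$ omits $z$ and $\infty$ on every $C_i$.
\end{proposition}

\begin{proof}
Compose $g$ with a M\"obius map sending $\infty$ to $0$ and $z$ to $\infty$. The $p_i$ are now simple zeros, and the values to be omitted are $0$ and $\infty$.

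\emph{Step 1: disjoint rays.} The closed set $\Sigma=B_g\cup g^{-1}\{0,\infty\}$ has dimension at most $n-2$, and each $p_i$ is isolated in it. Cover the ray in $U_i$ by a locally finite chain of small balls in $U_i$. In each ball the complement of $\Sigma$ is connected and dense. So we may replace the ray by a polygonal one in $U_i$ that meets $\Sigma$ only at $p_i$.

Since $n\geq3$, a small generic displacement of the vertices other than the $p_i$ makes these rays pairwise disjoint. They form a locally finite family of closed sets. Hence they have pairwise disjoint open neighborhoods $V_i\subset U_i$ with $V_i\cap\Sigma=\{p_i\}$. It suffices to work in one of them, and we drop the index.

\emph{Step 2: a tube.} On $V$ the map $g$ is a local homeomorphism into $\R^n$ that vanishes only at $p$. Give $V$ the smooth structure and the flat metric for which $g$ is a local isometry. By general position in this structure, $V$ contains a smoothly embedded ray $\gamma$ of $\Omega$ starting at $p$. We prolong it slightly backwards, so that $p$ is no longer its endpoint.

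Parametrize $\gamma$ by flat arc length $s\in[0,L)$, where $L\leq\infty$. Put $c=g\circ\gamma$, and choose smooth rotations $O(s)$ with $O(s)e_n=c'(s)$. By the tubular neighborhood theorem, there is a positive continuous function $\rho$ on $[0,L)$ such that
\[
(\zeta,s)\mapsto c(s)+O(s)\zeta,\qquad \zeta\in\R^{n-1},\ |\zeta|\leq\rho(s),
\]
lifts through $g$ to an embedding into $V$ that extends $\gamma$ and is proper as a map into $\Omega$. Decreasing $\rho$, we may assume that it is nonincreasing, that
\[
\rho\leq\min\{1/4,\,L-s\},\qquad \rho\,(|O'|+|O''|)\leq1/4,
\]
and that $\rho\leq|c|/2$ for $s$ near $L$.

Choose a smooth function $\kappa$ with $0<\kappa(u)\leq\rho(u)e^{-u}$, and put $r(s)=\int_s^L(u-s)\kappa(u)\,du$. Then $r>0$ and $r,|r'|,|r''|\leq\rho$. The solution of $ds/dt=r(s)$, $s(0)=0$, maps $[0,\infty)$ onto $[0,L)$. With $s=s(t)$, define
\[
\tau(\zeta,t)=c(s)+r(s)O(s)\zeta,\qquad|\zeta|\leq1,\ t\geq0.
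\]
Then $D\tau=rO(I+\mathcal E)$. Only the last column of $\mathcal E$ can be nonzero, and it equals $r'\zeta+rO^{-1}O'\zeta$, so $|\mathcal E|\leq1/2$. Hence $J_\tau>0$, and the singular values of $D\tau$ lie in $[r/2,3r/2]$. Differentiating once more gives $|D^2\tau|\leq Cr$.

\emph{Step 3: filling the tube.} For $x\in H$ put $y=(y',y_n)=x+e_n$ and
\[
\eta(x)=\Big(\frac{y'}{|y|+y_n},\ \log|y|\Big).
\]
The first component is a stereographic projection of $y/|y|$. So $\eta$ is a proper smooth embedding of $H$ into $\{|\zeta|\leq1,\ t\geq0\}$, and the points $(0,t)$ with $t>0$ lie in $\eta(\inte H)$. It has positive Jacobian, singular values between $1/(2|y|)$ and $1/|y|$, and $|D^2\eta|\leq C|y|^{-2}$.

Let $\Psi:H\to V$ be the lift of $\tau\circ\eta$ given by Step 2. The set $\Psi(H)$ is closed in $\Omega$ and contains $p$ in its interior. It will be the set $C_i$. Let $G$ and $B$ be the restrictions to $\partial H$ of $\tau\circ\eta$ and $D(\tau\circ\eta)$. Then $\det B>0$ and
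\[
|B|\leq6\ell(B),\qquad |B|\simeq\frac{r}{1+|x|},\qquad |DB|\leq\frac{Cr}{(1+|x|)^2}.
\]
The map $G=g\circ\Psi|_{\partial H}$ has no zeros, and $|G|\geq|c|-r\geq r$ for large $|x|$. So $r/|G|$ is bounded, and (\ref{slow}) holds for some $\Lambda$.

Let $S$ be the extension from Lemma \ref{ext}. Put $\tilde g=S\circ\Psi^{-1}$ on $\Psi(H)$ and $\tilde g=g$ on the rest of $V$. The two definitions agree on $\Psi(\partial H)$, which is a smooth hypersurface in the flat structure. In the flat charts $\tilde g$ is therefore locally Lipschitz and satisfies (\ref{qr}) with a constant $K_2(n)$. These charts are restrictions of $g$, so $\tilde g$ is $K_2K$-quasiregular. It is nonconstant because $S$ is.
\end{proof}

\section{A map that meets $F$ exactly once}

\begin{proposition}\label{once}
Let $F$ be omissible and let $b\in F$. There is a quasiregular map $f:\R^n\to\Rb$ with $f^{-1}(F)=\{0\}$, $f(0)=b$ and $i(0,f)=1$.
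\end{proposition}

\begin{proof}
Let $Q=[-1,1]^n$ and $\delta=1/100$. After a M\"obius transformation we may assume that $b=0$ and that the other points of $F$ lie outside $B(0,2\sqrt n)$. Then no point of $F$ is at distance less than $1$ from $\partial Q$. Write $\|x\|$ for the maximum norm, and put $\phi(x)=x/\|x\|$ outside $\inte Q$.

\emph{Step 1: a piecewise linear approximation.} The sets $\{tx:x\in\Gamma,\ 2^k\leq t\leq2^{k+1}\}$, where $\Gamma$ is a facet of $Q$ and $k\geq0$, divide $\R^n\setminus\inte Q$ into convex polytopes. Take an iterated barycentric subdivision so fine that every simplex $\sigma$ satisfies
\begin{equation}\label{fine}
\operatorname{diam}\phi(\sigma)<\delta,\qquad \|x\|<2\|x'\|\quad(x,x'\in\sigma).
\end{equation}
This is possible because the map $x\mapsto2x$ carries the subdivision of each shell onto that of the next.

For a vertex $v\in\partial Q$ put $u(v)=v$. For the other vertices choose $u(v)$ so that $|u(v)-\phi(v)|<\delta$ and $u(2v)=u(v)$. There are finitely many free values. By (\ref{fine}), the vertices of a given simplex that are not on $\partial Q$ receive independent free values. Those on $\partial Q$ are affinely independent. So for a generic choice, the affine extension of $u$ is nondegenerate on every $n$-simplex. Put $u=\mathrm{id}$ on $Q$. For $x,x'$ in the same simplex we have
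\begin{equation}\label{close}
|u(x)-\phi(x')|<2\delta,\qquad |u(x)-u(x')|<3\delta.
\end{equation}

\emph{Step 2: Alexander's construction.} Call an $n$-simplex $\sigma$ \emph{negative} if $u|_\sigma$ reverses orientation. For such $\sigma$, let $p_\sigma$ be its barycenter and let $c_\sigma=u(p_\sigma)$. Let $\nu_\sigma$ be the gauge of $\sigma$ about $p_\sigma$, so that $\nu_\sigma(p_\sigma)=0$ and $\nu_\sigma=1$ on $\partial\sigma$. Define
\[
g(x)=c_\sigma+\frac{u(x)-c_\sigma}{\nu_\sigma(x)^2}\quad\text{on each negative }\sigma,\qquad g=u\quad\text{elsewhere}.
\]
On a negative simplex, $g$ is $u$ followed by a bi-Lipschitz conjugate of the inversion in a sphere. So there it is sense-preserving and quasiconformal, it equals $u$ on $\partial\sigma$, and it has a simple pole at $p_\sigma$. Up to scaling the source, only finitely many pieces occur. Hence $g:\R^n\to\Rb$ is quasiregular, and its poles are the points $p_\sigma$.

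Let $D_\sigma=\{\nu_\sigma\leq1/2\}$. By (\ref{close}), $|g-c_\sigma|\leq6\delta$ on $\sigma\setminus D_\sigma$. Therefore
\begin{equation}\label{gphi}
|g-\phi|\leq8\delta\quad\text{outside }Q\cup\bigcup D_\sigma .
\end{equation}

\emph{Step 3: removing the poles.} For each negative $\sigma$ put
\[
U_\sigma=\Big\{x:\ \|x\|>\max\{1,\tfrac12\|p_\sigma\|\},\ |\phi(x)-\phi(p_\sigma)|<2\delta\Big\}\setminus\bigcup_{\sigma'\neq\sigma}D_{\sigma'}.
\]
These sets are open, they form a locally finite family, and $D_\sigma\subset U_\sigma$. Each $U_\sigma$ contains a ray from $p_\sigma$. Indeed, follow the half-line $\{tp_\sigma:t\geq1\}$, and whenever it meets another $D_{\sigma'}$, go around it inside $\inte\sigma'$. By (\ref{fine}) this path stays in $U_\sigma$. By (\ref{close}) and (\ref{gphi}),
\begin{equation}\label{ball}
|g-c_\sigma|\leq12\delta<1/2\quad\text{on }U_\sigma\setminus D_\sigma.
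\end{equation}
Proposition \ref{remove}, with any $z$, gives disjoint closed sets $C_\sigma\subset U_\sigma$ and a quasiregular map $\tilde g:\R^n\to\R^n$ that equals $g$ outside them.

The closed ball $\overline B(c_\sigma,1/2)$ misses $F$. Since $F$ is omissible, Lemma \ref{normal} provides a quasiregular map $E_\sigma:\R^n\to\Rb\setminus F$ that is the identity on this ball. There are only finitely many distinct points $c_\sigma$, so we may take the $E_\sigma$ from a finite list. The closed sets $C_\sigma\cup D_\sigma$ are pairwise disjoint and form a locally finite family. Define
\[
f=E_\sigma\circ\tilde g\quad\text{on }C_\sigma\cup D_\sigma,\qquad f=g\quad\text{elsewhere}.
\]
By (\ref{ball}), the formula $f=E_\sigma\circ\tilde g$ holds on the whole open neighborhood $U_\sigma\setminus\bigcup_{\sigma'\neq\sigma}C_{\sigma'}$ of $C_\sigma\cup D_\sigma$. So $f$ is quasiregular.

On $Q$ the map $f$ is the identity. On $C_\sigma\cup D_\sigma$ it omits $F$ because $E_\sigma$ does. At all other points it omits $F$ by (\ref{gphi}).
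\end{proof}

\section{Proof of Theorem \ref{main}}

After a M\"obius transformation of the target we may assume that $F\cap\overline B(0,3)=\emptyset$. By Lemma \ref{normal}, there is a quasiregular map $E:\R^n\to\Rb\setminus F$ equal to the identity on $B(0,3)$.

\begin{lemma}\label{models}
There is $K_3=K_3(n,F)$ such that, for every $b\in\Rb$, there are a $K_3$-quasiregular map $E_b:\R^n\to\Rb$ and a point $z_b\in\R^n$ with
\[
E_b=\mathrm{id}\ \text{on }B(0,2),\qquad E_b(z_b)=b,\qquad i(z_b,E_b)=1,\qquad E_b^{-1}(F)\subset\{z_b\}.
\]
\end{lemma}

\begin{proof}
For the finitely many $b\in F$, apply Lemma \ref{normal} to the map of Proposition \ref{once}. If $|b|<3$, take $E_b=E$ and $z_b=b$.

In the remaining case, choose a spherical ball about $b$ that misses $F\cup B(0,2)$. The set $E(\R^n\setminus B_E)$ is dense. So there is $z_b\notin B_E$ with $E(z_b)$ so close to $b$ that some $2$-quasiconformal diffeomorphism $\vartheta$, supported in this ball, moves $E(z_b)$ to $b$. Take $E_b=\vartheta\circ E$.
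\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a closed ball $D\subset\Omega\setminus A$, with center $p$. Let $g$ be a M\"obius map with $g(p)=\infty$ and $|g|<1$ outside $D$. The set $A$ is countable. So after adding a small generic vector to $g$, we have
\[
|g|<2\ \text{outside }D,\qquad g(a)\neq z_{b(a)}\quad(a\in A).
\]

Join each point of $A\cup\{p\}$ to the boundary of $\Omega$ in $\Rb$ by a shortest spherical geodesic. These are rays in $\Omega$. Since $A$ is discrete, only finitely many of them are longer than any given positive number, so they form a locally finite family. Divert the rays from $A$ around $D$. Then make all the rays polygonal and pairwise disjoint by general position. They have pairwise disjoint connected open neighborhoods $W_a\subset\Omega$, $a\in A\cup\{p\}$, which form a locally finite family and satisfy $W_a\cap D=\emptyset$ for $a\in A$.

Apply Proposition \ref{remove} to the pole $p$ of $g$ and the set $W_p$. We get a nonconstant $K_2$-quasiregular map $h:\Omega\to\R^n$ that equals $g$ outside $W_p$.

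Next fix $a\in A$ and put $z=z_{b(a)}$. Let $U$ be a ball about $g(a)$, so small that $z\notin U$ and $g^{-1}(U)\subset W_a$. Let $\beta$ be given by Lemma \ref{plant} with $m=m(a)$. The map $\beta\circ g$ has finitely many poles in $W_a$, all of them simple. Each is the starting point of a ray in $W_a\setminus\{a\}$. Apply Proposition \ref{remove} to these poles, with this $z$ and with all the $U_i$ equal to $W_a\setminus\{a\}$. We obtain a $K_0K_2$-quasiregular map $h_a$ on $\Omega$ with the following properties:
\begin{itemize}
\item[(i)] $h_a=g$ outside a subset $X_a$ of $W_a$ that is closed in $\Omega$;
\item[(ii)] $h_a$ has no poles in $W_a$;
\item[(iii)] $h_a(a)=z$ and $i(a,h_a)=m(a)$;
\item[(iv)] if $b(a)\in F$, then $h_a\neq z$ on $W_a\setminus\{a\}$.
\end{itemize}
For (iv), note that $b(a)\in F$ forces $|z|\geq2$, while $|g|<2$ on $W_a$. So by Lemma \ref{plant}, the only $z$-point of $\beta\circ g$ in $W_a$ is $a$. Proposition \ref{remove} creates no new ones.

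Finally define
\[
f=E_{b(a)}\circ h_a\quad\text{on }W_a\ (a\in A),\qquad f=E\circ h\quad\text{on }\Omega\setminus\bigcup_{a\in A}X_a.
\]
These sets are open and cover $\Omega$. On an overlap $W_a\setminus X_a$ both formulas give $g$, since there $h_a=h=g$ and $|g|<2$. So $f$ is well defined, nonconstant and $K_0K_2K_3$-quasiregular.

By (iii) and Lemma \ref{models}, $f(a)=b(a)$ and $i(a,f)=m(a)$ for all $a\in A$. The map $E$ omits $F$, and so does $E_b$ when $b\notin F$. Together with (iv), this shows that $f$ omits $F$ on $\Omega\setminus A$.
\end{proof}

\end{document}
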